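\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\GI}{\mathsf{GI}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pE}{\widetilde{\mathbf E}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uG}{{\underline\Gamma}}

\title{Polynomial Lasserre Gaps and NP-Hardness\\ for Robust Graph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
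\maketitle

\begin{abstract}
O'Donnell, Wright, Wu, and Zhou constructed $n$-vertex graphs that are not $(1-10^{-14})$-isomorphic but whose nonisomorphism requires sum-of-squares (SOS) proofs of degree $\Omega(n)$. They asked whether the gap can be amplified. We show that for every $\eps>0$ there are regular graphs of degree $\widetilde O(\eps^{-2})$ that require SOS degree $\widetilde\Omega(\eps^5)\cdot n$, although no bijection between them preserves more than an $\eps$ fraction of the edges. Here $\eps$ may be polynomially small: for every $\lambda\in(0,1)$ we get a gap of $1$ versus $\widetilde O(n^{-(1-\lambda)/5})$ at degree $\widetilde\Omega(n^\lambda)$. We also show that distinguishing $(1-\eps)$-isomorphic pairs from pairs that are not $\delta$-isomorphic is $\NP$-hard under deterministic reductions, on graphs of maximum degree $\mathrm{poly}(1/\delta)$. The proof does not use Unique Games, and unless $\NP\subseteq\BPP$ the problem stays hard for $\eps=1/\mathrm{polylog}(n)$.
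\end{abstract}

\section{Introduction}

Graph Isomorphism can be decided in quasipolynomial time~\cite{Bab16}, and in polynomial time on graphs of bounded degree~\cite{Luk82}. Both algorithms depend on group theory, and neither applies to graphs that are merely close to isomorphic. O'Donnell, Wright, Wu, and Zhou~\cite{OWWZ14} proved two lower bounds that help explain this. The SOS/Lasserre hierarchy needs linear degree to solve the problem, and a noisy version of the problem is hard if random 3XOR is hard.

In both results, a bijection between the ``far'' graphs is only shown to lose a tiny constant fraction of the edges. The authors did not expect their approach to reach arbitrarily small soundness, and posed amplification of the gaps as an open problem. We amplify both gaps, by way of a single reduction from a class of linear two-variable constraint systems.

\subsection{SOS/Lasserre gaps}

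For graphs $G,H$ with equally many vertices and equally many edges, let $\GI(G,H)$ be the largest fraction of the edges of $G$ that a bijection $V(G)\to V(H)$ can send to edges of $H$. The graphs are \emph{$\alpha$-isomorphic} if $\GI(G,H)\ge\alpha$.

Cai, F\"urer, and Immerman~\cite{CFI92} found nonisomorphic graphs that the Weisfeiler--Leman (WL) algorithm separates only in dimension $\Omega(n)$. The analogous SOS bound is due to Codenotti, Schoenebeck, and Snook~\cite{CSS14} and to~\cite{OWWZ14}, where the graphs also satisfy $\GI(G,H)<1-10^{-14}$. Recent work concerns edit distance in the dense regime. Dahan, Grohe, Neuen, and Novotn\'y~\cite{DGNN26} gave $k$-WL-equivalent graphs at distance $\Omega(n^2/k)$. Pikhurko and Verbitsky~\cite{PV26} reached the largest possible distance, $(1/4-o(1))n^2$, for $k=o(\log n)$. Their graphs have density about $1/2$, so $\GI$ is about $1/2$. We know of no earlier construction with linear SOS degree and arbitrarily small $\GI$. Our main result supplies one. Logarithms are to base~$2$.

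\begin{theorem}\label{thm:sos}
Let $q\ge8$ be a power of two and let $n\ge q^5$ be a multiple of $2q^3$. There are $q(q-1)$-regular $n$-vertex graphs $G$ and $H$ such that:
\begin{itemize}
\item $\GI(G,H)\le 120(\log q)/q$;
\item every SOS refutation of ``$G$ and $H$ are isomorphic'' has degree $\Omega\bigl(n/(q^5\log q)\bigr)$, with an absolute implied constant.
\end{itemize}
\end{theorem}

Taking $q=\Theta(\eps^{-1}\log(1/\eps))$, or $n=\Theta(q^{5/(1-\lambda)})$, gives the following.

\begin{corollary}\label{cor:sos}
Fix $\eps\in(0,1/2)$ and $\lambda\in(0,1)$. Each of the following holds for some pair of regular $n$-vertex graphs, for infinitely many $n$.
\begin{enumerate}
\item[(a)] The graphs have degree $O(\eps^{-2}\log^2(1/\eps))$, $\GI(G,H)\le\eps$, and refuting isomorphism requires SOS degree $\Omega(\eps^5n/\log^6(1/\eps))$.
\item[(b)] $\GI(G,H)=O(n^{-(1-\lambda)/5}\log n)$, and refuting isomorphism requires SOS degree $\Omega(n^\lambda/\log n)$.
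\end{enumerate}
\end{corollary}

For regular graphs these bounds have the right form, though we do not determine the best exponents. Any two $d$-regular graphs have $\GI\ge1/(d+1)$, as one sees by aligning two matchings given by Vizing's theorem. A random bijection gives $\GI\ge d/(n-1)$. So $\GI\le\eps$ forces $d=\Omega(1/\eps)$, and the exponent $1/5$ cannot be raised above $1/2$. Moreover, WL in dimension $O((n/d)\log n)=O(\eps n\log n)$ separates such a pair~\cite[Theorem~5.9]{DGNN26}, and SOS simulates WL~\cite{AM13}. Thus a polynomial loss in $\eps$ is unavoidable when $\eps$ is polynomially small.

As in~\cite{CFI92,OWWZ14}, we compare the label-extended graph of a linear system with that of its homogeneous version. The difficulty is that a bijection may scramble the labels of a variable, or move them to other variables, and must now be prevented from keeping even a small fraction of the edges. We use systems whose homogeneous version has many global solutions. A random solution picks out a copy of the constraint graph $X$, and these copies cover the homogeneous graph evenly. It is then enough to rule out approximate embeddings of $X$. Because $X$ is much smaller than the label-extended graph, a union bound can do this.

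Pikhurko and Verbitsky~\cite[Lemma~9]{PV26} also average over transversals. They choose one vertex independently from each fiber, which suits additive error in dense graphs; our transversals are correlated. The pseudo-expectation is that of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}. Codes over large fields were used earlier to obtain Lasserre gaps in~\cite{Tul09,BCVGZ12}.

\subsection{Robust graph isomorphism}

Call \emph{$(1-\eps,\delta)$-GI} the problem of distinguishing $\GI(G,H)\ge1-\eps$ from $\GI(G,H)\le\delta$. Under Feige's hypothesis on random 3XOR, \cite{OWWZ14} proved it hard for every $\eps>0$ and some $\delta$ close to~$1$. Makarychev, Manokaran, and Sviridenko~\cite{MMS14} proved it hard for all constants $\eps,\delta>0$ by a randomized reduction from Unique Games, which produces graphs of polynomially large degree. A proof of the Unique Games Conjecture has now been announced~\cite{OAI26}. We therefore regard hardness for constant $\eps,\delta$, with unrestricted degree and under $\NP\not\subseteq\BPP$, as known. Our second result goes further in three ways: the reduction is deterministic, the degree is bounded independently of $\eps$, and the errors may tend to zero.

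\begin{theorem}\label{thm:hard}
For every $\delta\in(0,1/2)$ there is $d=\delta^{-O(1)}$ for which (a) and (b) hold.
\begin{enumerate}
\item[(a)] For every $\eps>0$, $(1-\eps,\delta)$-GI on graphs of maximum degree at most $d$ is $\NP$-hard under deterministic many-one reductions.
\item[(b)] For every constant $C$, $(1-(\log n)^{-C},\delta)$-GI on graphs of maximum degree at most $d$ has no polynomial-time algorithm unless $\NP\subseteq\BPP$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(c)] There is $\kappa>0$ such that, for $\eps=2^{-(\log n)^\kappa}$, $(1-\eps,\eps)$-GI has no polynomial-time algorithm unless $\NP\subseteq\mathsf{BPTIME}(2^{\mathrm{polylog}(n)})$.
\end{enumerate}
\end{theorem}

Parts (b), for $C>1$, and (c) cannot be inherited from Unique Games. Given a unique game of value $1-\eps$, one can efficiently satisfy a $1-O(\eps\log n)$ fraction of its constraints~\cite{GT06}. In one respect Theorem~\ref{thm:hard} is weaker than the result of~\cite{OWWZ14}: our reduction has polynomial size, whereas theirs has linear size.

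\subsection{Rigidity of the constraint graph}

Both theorems need the constraint graph to be rigid, in the sense that a map sending it elsewhere keeps almost none of its edges. The robust asymmetry theorem of~\cite{OWWZ14} shows that a small constant fraction is lost. For Theorem~\ref{thm:sos} we prove that, in a random lift of the complete graph on $q$ vertices, only an $O((\log q)/q)$ fraction of the edges can be moved and kept.

For Theorem~\ref{thm:hard} we replace vertices by clouds and edges by bipartite gadgets, as in~\cite{MMS14}. Our gadgets have constant degree and $O(\log n/\log\log n)$ vertices, so they can be found by exhaustive search. Building a large rigid graph from small graphs found by search is an idea of Goldreich and Wigderson~\cite{GW21}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:red} gives the reduction, and Sections~\ref{sec:comp} and~\ref{sec:sound} prove its completeness and soundness. Section~\ref{sec:lift} analyzes random lifts, and Section~\ref{sec:hard} treats hardness. Section~\ref{sec:concl} lists open problems.

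\paragraph{Proofs of the main theorems.} Theorem~\ref{thm:sos} is derived in Section~\ref{sec:lift} from Lemmas~\ref{lem:soscomp} and~\ref{lem:sound} and three properties of a random instance. Theorem~\ref{thm:hard} is derived in Section~\ref{sec:hard} from Theorems~\ref{thm:xor} and~\ref{thm:red}.

\section{Preliminaries}\label{sec:prelim}

All graphs are simple and uncolored. We write $L^*$ for the dual of a vector space $L$, and $\val$ for the largest fraction of the constraints of an instance that can be satisfied simultaneously.

\subsection{SOS/Lasserre hierarchy}

Take indeterminates $\Pi[x\mapsto y]$ for $x\in V(G)$ and $y\in V(H)$. The \emph{axioms} are the polynomials
\[
\Pi[x\mapsto y]^2-\Pi[x\mapsto y],\qquad \sum_y\Pi[x\mapsto y]-1,\qquad \sum_x\Pi[x\mapsto y]-1,
\]
and, for each edge $xx'$ of $G$,
\begin{equation}\label{eq:edge}
\sum_{(y,y'):\,yy'\in E(H)}\Pi[x\mapsto y]\,\Pi[x'\mapsto y']-1.
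\end{equation}
A \emph{degree-$k$ pseudo-isomorphism} is a linear functional $\pE$ on real polynomials of degree at most $k$ such that $\pE[1]=1$, $\pE[p^2]\ge0$, and $\pE[Pp]=0$ for all axioms $P$ and polynomials $p$ for which these expressions are defined. If one exists, there is no SOS refutation of degree $k$. Summing~\eqref{eq:edge} over the edges gives the constraint used in~\cite{OWWZ14}, so our lower bound applies to their encoding.

\subsection{3XOR and parallel repetition}

A 3XOR instance $\cC$ is a list of $m$ equations over $\F_2$, each in three variables.

\begin{theorem}\label{thm:xor}
Consider distinguishing $\val(\cC)\ge1-\eps$ from $\val(\cC)\le1-\rho$.
\begin{enumerate}
\item[(a)] \textup{\cite{Has01}} For $\rho=0.4$ and every constant $\eps>0$, this is $\NP$-hard.
\item[(b)] \textup{\cite{HKLT19}} For $\rho=0.4$ and $\eps=(\log m)^{-C}$, with $C$ any constant, it has no polynomial-time algorithm unless $\NP\subseteq\BPP$.
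\item[(c)] \textup{\cite{KP06}} For some $\rho=\Omega(\log^{-3}m)$ and $\eps=2^{-\Omega(\sqrt{\log m})}$, it is $\NP$-hard under quasipolynomial-time reductions.
\end{enumerate}
\end{theorem}

A \emph{projection game} is a bipartite two-variable constraint system in which, on each edge, the left label determines the unique acceptable right label.

\begin{theorem}[\cite{Rao11}]\label{thm:rao}
If a projection game has value at most $1-\rho$, then its $T$-fold parallel repetition has value at most $2^{-\Omega(\rho^2T)}$, with an absolute implied constant.
\end{theorem}

\subsection{Random matchings}

A random set $E$ is \emph{$p$-spread} if $\Pr[S\subseteq E]\le p^{|S|}$ for every fixed set $S$.

\begin{fact}\label{fact:spread}
A uniform perfect matching between two sets of size $\ell$ is $(3/\ell)$-spread, and so is a union of independent such matchings on disjoint sets of pairs. If $E$ is $p$-spread, $P$ is fixed, and $t>0$, then
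\[
\Pr[\,|E\cap P|\ge t\,]\le(3p|P|/t)^t.
\]
\end{fact}

\begin{proof}
A matching contains $j$ given pairs with probability at most $(\ell-j)!/\ell!\le(\ell!)^{-j/\ell}\le(3/\ell)^j$. The tail bound is trivial if $3p|P|>t$. Otherwise take a union bound over the subsets of $P$ of size $\lceil t\rceil$, using $\binom ab\le(3a/b)^b$.
\end{proof}

\section{Reduction from subspace games to graph isomorphism}\label{sec:red}

\begin{definition}
Let $\F$ be a finite field of characteristic $2$ and let $W$ be a finite-dimensional $\F$-vector space. A \emph{subspace game} $\Gamma$ consists of a graph $X=(V,E)$, a subspace $L_v\subseteq W$ for each vertex $v$, and a \emph{shift} $b_e\in(L_u\cap L_v)^*$ for each edge $e=uv$. A \emph{labeling} $f$ assigns some $f_v\in L_v^*$ to each vertex. It \emph{satisfies} $e=uv$ if
\[
f_u+f_v=b_e\quad\text{on }L_u\cap L_v.
\]
We require $\dim(L_u+L_v)$ to be the same for all edges. The game $\uG$ is obtained by setting every shift to zero.
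\end{definition}

\begin{definition}
The graph $G_\Gamma$ has a vertex $(v,g)$ for each $v\in V$ and $g\in L_v^*$; we say it lies \emph{over} $v$. For each edge $e=uv$, we join $(u,g)$ to $(v,g')$ whenever the labels $g,g'$ satisfy $e$. These edges form the \emph{bundle} over $e$.
\end{definition}

The bundle over $uv$ has $|L_u||L_v|/|L_u\cap L_v|=|L_u+L_v|$ edges. So all bundles in $G_\Gamma$ and $G_\uG$ have the same size.

\paragraph{The reduction.} The game $\Gamma$ is mapped to the pair $(G_\Gamma,G_\uG)$.

\section{Completeness}\label{sec:comp}

For a labeling $f$, define the bijection $\pi_f(v,g)=(v,g+f_v)$ from $V(G_\Gamma)$ to $V(G_\uG)$.

\begin{lemma}[Completeness]\label{lem:comp}
$\GI(G_\Gamma,G_\uG)\ge\val(\Gamma)$.
\end{lemma}

\begin{proof}
An edge of the bundle over $e$ is sent by $\pi_f$ to an edge of $G_\uG$ if and only if $f$ satisfies $e$. All bundles have the same size.
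\end{proof}

\subsection{SOS completeness}

A \emph{flow} is a family $y=(y_e)_{e\in E}$ with $y_{uv}\in L_u\cap L_v$. Its \emph{boundary} $\partial y\in\bigoplus_vL_v$ is given by $(\partial y)_v=\sum_{e\ni v}y_e$. We write $|y|$ and $|\partial y|$ for the numbers of nonzero coordinates. For $0<\gamma\le1$, the game is \emph{$(K,\gamma)$-expanding} if $|\partial y|\ge\gamma|y|$ whenever $|y|\le K$.

\begin{lemma}[SOS completeness]\label{lem:soscomp}
If $\Gamma$ is $(K,\gamma)$-expanding and $k+2\le\gamma K/4$, then $G_\Gamma$ and $G_\uG$ have a degree-$k$ pseudo-isomorphism.
\end{lemma}

\begin{proof}
Let $\tr\colon\F\to\F_2$ be the trace. The characters
\[
\chi_w(f)=(-1)^{\tr\sum_vf_v(w_v)},\qquad w\in\textstyle\bigoplus_vL_v,
\]
form a basis of the real functions on labelings. Let $\mathcal F_j$ be the span of those with $|w|\le j$. It contains every function of at most $j$ labels.

Call $w$ \emph{derivable} if $w=\partial y$ for some flow with $|y|\le K/2$. This $y$ is unique: the sum of two such flows has size at most $K$ and zero boundary, so it vanishes. Put $b(y)=\sum_eb_e(y_e)$. Define a linear functional by $\cE[\chi_w]=(-1)^{\tr b(y)}$ if $w$ is derivable, and $\cE[\chi_w]=0$ otherwise. Then $\cE[1]=1$.

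If $w$ is derivable and $|w|\le k+2$, expansion gives $|y|\le K/4$. Hence for derivable $w,w'$ with $|w|,|w'|\le k+2$,
\begin{equation}\label{eq:mult}
w+w'\text{ is derivable, and }\ \cE[\chi_{w+w'}]=\cE[\chi_w]\,\cE[\chi_{w'}].
\end{equation}

\emph{Positivity.} On $\{w:|w|\le k/2\}$, write $w\sim w'$ if $w+w'$ is derivable. By~\eqref{eq:mult} this is an equivalence relation. Choose a representative $w_0$ of each class, and put $s(w)=\cE[\chi_{w+w_0}]$ for $w$ in that class. Then $\cE[\chi_w\chi_{w'}]$ equals $s(w)s(w')$ if $w\sim w'$, and $0$ otherwise. Therefore
\[
\cE\Bigl[\bigl(\textstyle\sum_wp_w\chi_w\bigr)^2\Bigr]=\displaystyle\sum_{\text{classes }A}\Bigl(\sum_{w\in A}p_ws(w)\Bigr)^2\ge0.
\]

\emph{Constraints.} Let $1_e(f)$ indicate that $f$ satisfies $e$. This function is the average of $(-1)^{\tr b(y)}\chi_{\partial y}$ over the flows $y$ that vanish outside $e$. For such $y$, the boundary $\partial y$ is derivable and $|\partial y|\le2$. If $|w|\le k$, then by~\eqref{eq:mult} $w$ is derivable exactly when $w+\partial y$ is, and $\cE[\chi_{\partial y}\chi_w]=(-1)^{\tr b(y)}\cE[\chi_w]$. Averaging over $y$ gives
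\begin{equation}\label{eq:sat}
\cE[1_e\,p]=\cE[p]\qquad\text{for all }p\in\mathcal F_k.
\end{equation}

\emph{Substitution.} Replace $\Pi[x\mapsto x']$ by the indicator of $\pi_f(x)=x'$, which depends on one label. A polynomial of degree $j$ becomes an element of $\mathcal F_j$. Let $\pE$ be $\cE$ applied after this substitution. Positivity was shown above. The first three kinds of axiom become the zero function, because $\pi_f$ is a bijection. For an edge in the bundle over $e$, the axiom~\eqref{eq:edge} becomes $1_e-1$, which is handled by~\eqref{eq:sat}.
\end{proof}

\begin{remark}
By~\eqref{eq:sat}, we may add as an axiom any polynomial that vanishes at $\pi_f$ whenever $f$ satisfies one specified edge. This covers the other usual encodings of isomorphism, including the equations $A_G\Pi=\Pi A_H$ on adjacency matrices used in~\cite{AM13}.
\end{remark}

\section{Soundness}\label{sec:sound}

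An \emph{embedding} is any injective map $\varphi\colon V(X)\to V(G_\Gamma)$. It \emph{keeps} the edge $uv$ of $X$ if $\varphi(u)\varphi(v)$ is an edge of $G_\Gamma$. Its \emph{shadow} $\psi\colon V(X)\to V(X)$ sends $v$ to the vertex over which $\varphi(v)$ lies. If $e$ is kept, then $\psi(e)$ is an edge of $X$.

\begin{lemma}[Soundness]\label{lem:sound}
Some embedding keeps at least a $\GI(G_\Gamma,G_\uG)$ fraction of the edges of $X$.
\end{lemma}

\begin{proof}
For $z\in W^*$, define $s_z\colon V(X)\to V(G_\uG)$ by $s_z(v)=(v,z|_{L_v})$. Fix an edge $uv$. Two functionals on $L_u$ and $L_v$ that agree on $L_u\cap L_v$ have a unique common extension to $L_u+L_v$. So for uniform $z$, the pair $s_z(u)s_z(v)$ is a uniform edge of the bundle over $uv$ in $G_\uG$. If $uv$ is uniform as well, this pair is a uniform edge of $G_\uG$.

Let $\pi\colon V(G_\uG)\to V(G_\Gamma)$ be an optimal bijection. Each $\pi\circ s_z$ is an embedding, and the expected fraction of edges it keeps is exactly $\GI(G_\Gamma,G_\uG)$.
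\end{proof}

\section{Random lifts are rigid}\label{sec:lift}

In this section we prove Theorem~\ref{thm:sos}. Put $h=n/q^3$, an even integer with $h\ge q^2$, and put $N=qh$.

Let $\F=\F_q$ and $V=\F\times[h]$. The first coordinate $c(v)$ of a vertex is its \emph{class}. Form $X$ by placing an independent uniform perfect matching between every two classes. Then $X$ is $(q-1)$-regular, the neighbors of a vertex have distinct classes, and $E$ is $(3/h)$-spread.

Let $W$ be the space of univariate polynomials of degree at most $2$ over $\F$, and let
\[
L_v=\{w\in W:w(c(v))=0\}.
\]
If $c(u)\ne c(v)$, then $\dim(L_u\cap L_v)=1$ and $L_u+L_v=W$. For each such pair choose $b_{uv}\in(L_u\cap L_v)^*$ uniformly, independently of everything else. This defines a game $\Gamma$ on $X$. Both $G_\Gamma$ and $G_\uG$ are $q(q-1)$-regular and have $q^2N=n$ vertices.

Say that an embedding \emph{displaces} an edge $e$ if it keeps $e$ and $\psi(e)\ne e$. We need three lemmas.

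\begin{lemma}\label{lem:expand}
Let $\gamma=1/\log(128q)$ and $K=2^{-39}N/q^3$. With probability at least $4/5$, the game $\Gamma$ is $(K,\gamma)$-expanding.
\end{lemma}

\begin{lemma}\label{lem:value}
With probability at least $1-q^{-N}$, no labeling satisfies $3N\log q$ or more edges.
\end{lemma}

\begin{lemma}[Rigidity]\label{lem:rigid}
With probability at least $1-7\cdot2^{-N}$, no embedding displaces $48N\log q$ or more edges.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Fix an outcome satisfying all three lemmas, and take $G=G_\Gamma$ and $H=G_\uG$. We have $\gamma K=\Omega(n/(q^5\log q))$, so Lemma~\ref{lem:soscomp} gives the degree bound.

Consider an embedding $\varphi$ with shadow $\psi$. If a kept edge is not displaced, then $\psi$ either swaps its endpoints or fixes both. Edges of the first kind form a matching, so there are at most $N/2$ of them. Edges of the second kind are satisfied by any labeling $f$ with $\varphi(v)=(v,f_v)$ at the fixed points of $\psi$. So $\varphi$ keeps at most $48N\log q+N/2+3N\log q\le52N\log q$ edges. By Lemma~\ref{lem:sound},
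\[
\GI(G,H)\le\frac{52N\log q}{N(q-1)/2}\le\frac{120\log q}{q}.\qedhere
\]
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Put $\theta=2/3+\gamma$, and note that $\gamma\le1/10$. For an integer $1\le s\le K$, we bound the probability that some $s$ edges of $X$ lie within a set of $\lfloor\theta s\rfloor$ vertices. The function $(3N/x)^x$ increases on $(0,N]$, so there are at most $(3N/(\theta s))^{\theta s}\le(4.5N/s)^{\theta s}$ such sets. Each contains at most $s^2/2$ pairs. By Fact~\ref{fact:spread} the probability is at most
\[
\Bigl(\frac{4.5N}{s}\Bigr)^{\theta s}\Bigl(\frac{4.5qs}{N}\Bigr)^s\le\Bigl(21q\,(K/N)^{1/3-\gamma}\Bigr)^s.
\]
Since $(128q)^\gamma=2$, we have $K/N=(128q)^{-(3+18\gamma)}$. Also $(3+18\gamma)(1/3-\gamma)\ge1$. The bound is thus at most $(21/128)^s\le6^{-s}$, and these sum to at most $1/5$.

Suppose then that for $1\le s\le K$ any $s$ edges cover more than $\theta s$ vertices. Let $y$ be a flow with $|y|=s$. At most $2s/3$ vertices meet three or more edges of its support, so at least $\gamma s$ vertices $v$ meet exactly one or two. If $v$ meets one, then $(\partial y)_v\ne0$. If $v$ meets two, say $vu$ and $vu'$, then $(\partial y)_v=0$ would mean $y_{vu}=y_{vu'}$. This would be a nonzero polynomial of degree at most $2$ with the three distinct roots $c(v),c(u),c(u')$, which is impossible. Hence $|\partial y|\ge\gamma s$.
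\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:value}]
Fix $X$ and a labeling. Each of the at most $Nq/2$ edges is satisfied independently with probability $1/q$. Let $t=3N\log q$. By Fact~\ref{fact:spread}, at least $t$ edges are satisfied with probability at most $(3N/(2t))^t\le2^{-t}=q^{-3N}$. There are $q^{2N}$ labelings.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Both the source and the target of an embedding depend on $X$, so we first decouple them. Fix all the shifts and an ordering of $\F$. Let $r=6\log q\ge18$ and $t=rN$.

For classes $a<a'$ and $i\in[h]$, the \emph{slot} $(a,a',i)$ holds the edge from the vertex $(a,i)$ to class $a'$. Each edge occupies exactly one slot. For each pair $a<a'$, color a uniformly random half of its $h$ slots red and the rest blue, independently of the other pairs and of $X$. Edges inherit the colors of their slots. Let $G_{\rm blue}$ be the union of the bundles over blue edges. Let $\mathcal B$ be the event that some embedding sends at least $t$ red edges to edges of $G_{\rm blue}$.

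Suppose $X$ has an embedding that displaces $M\ge8t$ edges. For each displaced $e$, the edges $e$ and $\psi(e)$ occupy different slots. So $e$ is red and $\psi(e)$ is blue with probability at least $1/4$ over the coloring. The number of such $e$ is at most $M$ and has mean at least $M/4$. It is therefore at least $M/8\ge t$ with probability at least $1/7$. It follows that the lemma's conclusion fails with probability at most $7\Pr[\mathcal B]$.

To bound $\Pr[\mathcal B]$, condition on the coloring and on the blue edges. This fixes $G_{\rm blue}$, whose maximum degree is at most $q^2$. The red edges are independent uniform perfect matchings between sets of size $h/2$, so they are $(6/h)$-spread. Fix an embedding $\varphi$. By injectivity, it sends at most $Nq^2/2$ pairs of vertices to edges of $G_{\rm blue}$. Write $x=h/q^2\ge1$, so that $n=q^5x$. The probability that at least $t$ of these pairs are red edges is at most
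\[
\Bigl(\frac{9Nq^2}{ht}\Bigr)^t=\Bigl(\frac{9}{rx}\Bigr)^{rN}\le(2x)^{-rN}\le(q^6x)^{-N}\le(2n)^{-N}.
\]
The set of embeddings does not depend on $X$ and has size at most $n^N$. Hence $\Pr[\mathcal B]\le2^{-N}$.
\end{proof}

\section{Hardness from worst-case 3XOR}\label{sec:hard}

Theorem~\ref{thm:hard} is a consequence of the following reduction.

\begin{theorem}\label{thm:red}
Let $\delta,\rho\in(0,1/2)$ and $T=\lceil A\rho^{-2}\log(1/\delta)\rceil$, where $A$ is a sufficiently large absolute constant. From a 3XOR instance $\cC$ with $m\ge2$ equations one can construct graphs $G,H$, with equally many edges and $n\le m^{O(T)}$ vertices each, such that:
\begin{enumerate}
\item[(i)] if $\val(\cC)\ge1-\eps$, then $\GI(G,H)\ge1-T\eps$;
\item[(ii)] if $\val(\cC)\le1-\rho$, then $\GI(G,H)\le\delta$.
\end{enumerate}
For fixed $\delta$ and $\rho$, there is a deterministic polynomial-time construction with maximum degree $2^{O(T)}$. For arbitrary $\delta$ and $\rho$, there is a randomized construction in time $m^{O(T)}$ for which (i) always holds and (ii) holds with probability at least $0.9$.
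\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For (a) and (b), take $\rho=0.4$. Then $T=O(\log(1/\delta))$, the degree is $\delta^{-O(1)}$, and $\log n=O_\delta(\log m)$. Apply Theorem~\ref{thm:xor}(a) with error $\eps/T$, or Theorem~\ref{thm:xor}(b) with exponent $C+1$.

For (c), use Theorem~\ref{thm:xor}(c) and the randomized construction with $\delta=2^{-\sqrt{\log m}}$. Then $T=O(\log^{6.5}m)$, so the running time is quasipolynomial and $\log n=O(\log^{7.5}m)$. Both $T\eps$ and $\delta$ are $2^{-\Omega(\sqrt{\log m})}$, while $(\log n)^{1/16}=o(\sqrt{\log m})$. So $\kappa=1/16$ works.
\end{proof}

To prove Theorem~\ref{thm:red}, we turn $\cC$ into a subspace game and then make its constraint graph rigid.

\subsection{The game}

\begin{lemma}\label{lem:game}
Given $\cC$ and $T$, one can construct in time $m^{O(T)}$ a subspace game on a bipartite graph with $m^{O(T)}$ edges, maximum degree $2^{O(T)}$, all left degrees equal to $3^T$, and $|L_v|\le4^T$. Its value is at least $1-T\eps$ if $\val(\cC)\ge1-\eps$, and at most $2^{-\Omega(\rho^2T)}$ if $\val(\cC)\le1-\rho$.
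\end{lemma}

\begin{proof}
We first bound the number of occurrences of each variable, by the expander replacement of~\cite{PY91}. Give each occurrence its own copy of the variable. On the copies of a variable, place a constant-degree expander in which any set $S$ of at most half the vertices has at least $|S|$ outgoing edges. For each expander edge $xx'$, add equations $x+y+y'=0$ and $x'+y+y'=0$ with new variables $y,y'$. Both can be satisfied if $x=x'$, and one must fail otherwise. Switching the minority copies $S$ to the majority value therefore repairs at least $|S|$ equations and breaks at most $|S|$. So the minimum number of violated equations is unchanged, and the number of equations grows by at most a constant factor. We may thus assume that each variable occurs $O(1)$ times, after replacing $\rho$ by $\Omega(\rho)$.

Let $W=\F_2^2$, with nonzero vectors $w_i$ for $i\in\Z_3$. These sum to zero. For each equation $C$ and each $j\in\Z_3$, create a left vertex $(C,j)$ with subspace $W$. For each variable $x$ and each $i\in\Z_3$, create a right vertex $(x,i)$ with subspace $\langle w_i\rangle$. If $C$ is $x_0+x_1+x_2=b$, join $(C,j)$ to $(x_k,j+k)$ for each $k\in\Z_3$, with the shift that sends $w_{j+k}$ to $b$. This is a projection game.

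Identify the label of $(x,i)$ with its value $\tau(x,i)$ on $w_i$. Some label of $(C,j)$ satisfies all three of its edges if and only if
\begin{equation}\label{eq:xor}
\sum_k\tau(x_k,j+k)=b.
\end{equation}
Taking $\tau(x,i)$ independent of $i$ shows that the game has value at least $\val(\cC)$. Conversely, if~\eqref{eq:xor} holds for all three $j$, then summing shows that the assignment $x\mapsto\sum_i\tau(x,i)$ satisfies $C$. So each equation violated by this assignment costs one of its nine edges, and $\val(\cC)\le1-\rho$ implies value at most $1-\rho/9$.

The $T$-fold parallel repetition is again a subspace game. Its ambient space is $W^T$, its subspaces are the products of the original ones, and its shifts act coordinatewise. On every edge $L_u+L_v=W^T$. The bounds on the value follow from $(1-\eps)^T\ge1-T\eps$ and Theorem~\ref{thm:rao}.
\end{proof}

\subsection{Edge gadgets}

A \emph{gadget} is a $D$-regular bipartite graph with $h$ vertices on each side. A family of gadgets is \emph{$\eta$-good} if it has the following properties.
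\begin{enumerate}
\item[(G1)] In each gadget, any set $U$ of at most $\eta^2h$ vertices spans at most $\eta D|U|$ edges.
\item[(G2)] In each gadget, any left set $S$ and right set $S'$ are joined by at most $18D|S||S'|/h+3h$ edges.
\item[(G3)] Any bijection between the vertex sets of two different members preserves at most $9h$ edges.
\end{enumerate}

\begin{lemma}\label{lem:gadget}
Let $\eta\le1/6$ and $D\ge12/\eta$. For fixed $\eta$ and $D$, an $\eta$-good family of $M$ gadgets with $h\le D^4+D+\log(2M)$ can be found in deterministic time $\mathrm{poly}(M)$. If $\eta D\ge2\log M+12$, then one with $h=D^4$ can be sampled in time $\mathrm{poly}(M,D)$, with success probability at least $0.9$.
\end{lemma}

\begin{proof}
Let $h\ge D^4$ be a multiple of $D$. Split each side into $D$ blocks of size $h/D$, and put an independent uniform perfect matching between every left block and every right block. This random gadget is $(3D/h)$-spread. We apply Fact~\ref{fact:spread} three times.

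For (G1), let $|U|=j=xh$ with $x\le\eta^2\le1/36$. There are at most $(6/x)^j$ choices of $U$, each containing at most $j^2/4$ left-right pairs. Since $9x/(4\eta)\le\frac94\sqrt x\le x^{1/4}$ and $\eta D\ge12$, the failure probability for this $j$ is at most
\[
(6/x)^j\bigl(9x/(4\eta)\bigr)^{\eta Dj}\le\bigl(6x^{\eta D/6}\bigr)^j\le6^{-\eta Dj/4}.
\]
The sum over $j\ge1$ is at most $2^{1-\eta D/2}$.

For (G2), each of the $4^h$ pairs $(S,S')$ fails with probability at most $2^{-3h}$. The total is at most $2^{-h}$.

For (G3), fix another gadget. Each of the $(2h)!\le h^{3h}$ bijections sends $Dh$ pairs to edges of that gadget. At least $9h$ of these pairs are present with probability at most $(D^2/h)^{9h}\le h^{-4h}$. The total is at most $h^{-h}$.

For the randomized statement, sample $M$ gadgets independently. The failure probability is at most $M(2^{1-\eta D/2}+2^{-h})+M^2h^{-h}<0.1$.

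For the deterministic statement, let $h$ be the least multiple of $D$ with $h\ge D^4$ and $h^h\ge2M$. A random gadget extends any good family of fewer than $M$ members, except with probability at most $2^{-5}+2^{-h}+1/2<1$. So the family can be built greedily. Each step tries at most $h^{Dh}$ candidates and tests each in time $Mh^{O(h)}$. For fixed $D$, the choice of $h$ gives $h^h=\mathrm{poly}(M)$.
\end{proof}

\subsection{Composition}

Let $\Gamma_0$ be a subspace game on a bipartite graph $X_0$ with $M$ edges, and let $(Y_e)_{e\in E(X_0)}$ be a family of gadgets. Form $X$ by replacing each vertex $v$ with a \emph{cloud} $Q_v$ of $h$ vertices, and each edge $e=uv$ with a copy of $Y_e$ between $Q_u$ and $Q_v$. Vertices of $Q_v$ get the subspace $L_v$, and edges of $Y_e$ get the shift $b_e$. Call the resulting game $\Gamma$. It has $MDh$ edges. Labelings that are constant on clouds show that $\val(\Gamma)\ge\val(\Gamma_0)$.

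\begin{lemma}\label{lem:compose}
Let $\delta_0\le1/2$. Suppose that $X_0$ has maximum degree at most $\Delta$, that all its left degrees are at least $1/\delta_0$, and that $|L_v|\le R$ for all $v$. Let $\eta=\delta_0/(4\Delta)$ and $D\ge42\Delta R^2/(\eta^2\delta_0)$. If the family is $\eta$-good, then
\[
\GI(G_\Gamma,G_\uG)\le18\val(\Gamma_0)+2\delta_0.
\]
\end{lemma}

\begin{proof}
Fix an embedding $\varphi$ of $X$. Its shadow $\psi$ is at most $R$-to-one. A kept edge of $Y_e$ is sent by $\psi$ to an edge of some $Y_{e'}$. Call it \emph{foreign} if $e'\ne e$. If $e'=e$, call it \emph{reversed} if $\psi$ sends each endpoint to the opposite cloud, and \emph{aligned} if each endpoint stays in its own cloud.

\begin{claim}\label{cl:foreign}
At most a $2\eta\Delta+18\Delta R^2/(\eta^2D)$ fraction of the edges of $X$ are foreign.
\end{claim}
\begin{claim}\label{cl:rev}
At most a $\delta_0$ fraction are reversed.
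\end{claim}
\begin{claim}\label{cl:al}
At most an $18\val(\Gamma_0)+3R^2/D$ fraction are aligned.
\end{claim}

We have $2\eta\Delta=\delta_0/2$, and the two terms involving $D$ sum to at most $\delta_0/2$. The result now follows from Lemma~\ref{lem:sound}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:foreign}]
Fix $e$. For each edge $e'=aa'$ of $X_0$, let $U_{e'}$ be the set of vertices of $Y_e$ that $\psi$ sends into $Q_a\cup Q_{a'}$. An edge of $Y_e$ that is sent into $Y_{e'}$ lies within $U_{e'}$. Each vertex belongs to at most $\Delta$ of these sets, so $\sum_{e'}|U_{e'}|\le2\Delta h$.

By (G1), the sets with $|U_{e'}|\le\eta^2h$ together span at most $2\eta\Delta Dh$ edges. There are at most $2\Delta/\eta^2$ larger sets. Consider one of them, with $e'\ne e$. For each point of $\psi(U_{e'})$, retain one preimage in $U_{e'}$, chosen uniformly and independently. An edge sent into $Y_{e'}$ has both endpoints retained with probability at least $R^{-2}$. On the retained vertices $\psi$ is injective, so it extends to a bijection $V(Y_e)\to V(Y_{e'})$. By (G3), at most $9R^2h$ edges of $Y_e$ are sent into $Y_{e'}$. Add these bounds and divide by $|E(Y_e)|=Dh$.
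\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:rev}]
Let $x\in Q_u$, with $u$ a left vertex. A reversed edge at $x$ belongs to $Y_{uv}$ for the unique $v$ with $\psi(x)\in Q_v$. So there are at most $D$ reversed edges at $x$. Since $X_0$ has at most $\delta_0M$ left vertices, there are at most $\delta_0MDh$ reversed edges.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:al}]
For $x\in Q_v$ with $\psi(x)\in Q_v$, define $\alpha(x)\in L_v^*$ by $\varphi(x)=(\psi(x),\alpha(x))$. For the other $x\in Q_v$, put $\alpha(x)=0$. All edges of $Y_e$ carry the same constraint, so the $\alpha$-labels of an aligned edge of $Y_e$ satisfy $e$.

For $e=uv$, let $p_e$ be the fraction of pairs in $Q_u\times Q_v$ whose $\alpha$-labels satisfy $e$. Apply (G2) to each of the at most $R^2$ satisfying pairs of labels. This shows that $Y_e$ has at most $18p_eDh+3R^2h$ aligned edges. Now label each $v$ by $\alpha(x)$, for an independent uniform $x\in Q_v$. This satisfies $e$ with probability $p_e$, so the average of the $p_e$ is at most $\val(\Gamma_0)$.
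\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $\delta_0=\delta/20$ and let $\Gamma_0$ be the game of Lemma~\ref{lem:game}. For $A$ large enough, $3^T\ge1/\delta_0$, and $\val(\cC)\le1-\rho$ implies $\val(\Gamma_0)\le\delta_0$. We have $\Delta,R=2^{O(T)}$, so the hypotheses of Lemmas~\ref{lem:gadget} and~\ref{lem:compose} are met with $D=2^{O(T)}$. For the randomized construction, increase $D$ if necessary so that $\eta D\ge2\log M+12$.

Build $\Gamma$ from the gadgets of Lemma~\ref{lem:gadget}, and output $(G_\Gamma,G_\uG)$. These graphs have $m^{O(T)}$ vertices and maximum degree at most $\Delta DR$. Part (i) follows from Lemma~\ref{lem:comp}, whatever the gadgets are. When the family is good, Lemma~\ref{lem:compose} gives (ii), since $18\delta_0+2\delta_0=\delta$.
\end{proof}

\section{Conclusions}\label{sec:concl}

The SOS gap for Graph Isomorphism can be any constant at linear degree, and polynomially large at polynomial degree. Two exponents remain open. At degree $n^{\Omega(1)}$, the best gap for regular graphs lies between roughly $n^{1/5}$ and $n^{1/2}$. At linear degree, the smallest value of $\GI$ for $d$-regular graphs lies between $1/(d+1)$ and $O(d^{-1/2}\log d)$.

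Theorem~\ref{thm:red} transfers any improvement in the completeness of 3XOR. For example, $\NP$-hardness of $1-m^{-c}$ versus a constant below~$1$ would give $\NP$-hardness of $(1-n^{-c'},\delta)$-GI for each fixed $\delta$. Finally, we amplify the gap in the game before passing to graphs. Whether some graph product amplifies $\GI$ for arbitrary pairs, as proposed in~\cite{OWWZ14}, is not settled here.

\begin{thebibliography}{OWWZ14}
\small
\bibitem[AM13]{AM13} A.~Atserias and E.~Maneva. Sherali--Adams relaxations and indistinguishability in counting logics. \emph{SIAM J. Comput.}, 2013.
\bibitem[Bab16]{Bab16} L.~Babai. Graph isomorphism in quasipolynomial time. \emph{STOC}, 2016.
\bibitem[BCV+12]{BCVGZ12} A.~Bhaskara, M.~Charikar, A.~Vijayaraghavan, V.~Guruswami, and Y.~Zhou. Polynomial integrality gaps for strong SDP relaxations of Densest $k$-subgraph. \emph{SODA}, 2012.
\bibitem[CFI92]{CFI92} J.-Y.~Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 1992.
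\bibitem[CSS14]{CSS14} P.~Codenotti, G.~Schoenebeck, and A.~Snook. Graph isomorphism and the Lasserre hierarchy. arXiv:1401.0758.
\bibitem[DGNN26]{DGNN26} A.~Dahan, M.~Grohe, D.~Neuen, and T.~Novotn\'y. Robust graph isomorphism, quadratic assignment and VC dimension. arXiv:2604.12584.
\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 2001.
\bibitem[GT06]{GT06} A.~Gupta and K.~Talwar. Approximating unique games. \emph{SODA}, 2006.
\bibitem[GW21]{GW21} O.~Goldreich and A.~Wigderson. Robustly self-ordered graphs: constructions and applications to property testing. arXiv:2112.00673.
\bibitem[H{\aa}s01]{Has01} J.~H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM}, 2001.
\bibitem[HKLT19]{HKLT19} P.~Harsha, S.~Khot, E.~Lee, and D.~Thiruvenkatachari. Improved 3LIN hardness via linear label cover. \emph{APPROX}, 2019.
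\bibitem[KP06]{KP06} S.~Khot and A.~K.~Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. \emph{ICALP}, 2006.
\bibitem[Luk82]{Luk82} E.~Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. \emph{J. Comput. System Sci.}, 1982.
\bibitem[MMS14]{MMS14} K.~Makarychev, R.~Manokaran, and M.~Sviridenko. Maximum quadratic assignment problem: reduction from maximum label cover and LP-based approximation algorithm. arXiv:1403.7721.
\bibitem[Ope26]{OAI26} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.
\bibitem[OWWZ14]{OWWZ14} R.~O'Donnell, J.~Wright, C.~Wu, and Y.~Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. \emph{SODA}, 2014. arXiv:1401.2436.
\bibitem[PV26]{PV26} O.~Pikhurko and O.~Verbitsky. Edit distance and domination within Weisfeiler--Leman classes. arXiv:2612.11574.
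\bibitem[PY91]{PY91} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.}, 1991.
\bibitem[Rao11]{Rao11} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.}, 2011.
\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem[Tul09]{Tul09} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. \emph{STOC}, 2009.
\end{thebibliography}

\end{document}
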